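\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[cm]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\dd{\mathrm{d}}
\def\e{\mathrm{e}}
\def\V{\mathcal{V}}
\def\Lip{\mathrm{Lip}}
\def\p{\mathsf{p}}
\def\uu{\underline{u}}
\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}

\title[Stretched-exponential mixing without viscosity]{Stretched-exponential convergence to the invariant measure\\ of a multidimensional inviscid stochastic scalar conservation law}
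\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stochastic conservation laws, Invariant measure, Mixing rate, Shock waves}
\subjclass[2020]{60H15, 35L65, 35R60, 37A25}

\begin{document}

\begin{abstract}
We consider a scalar conservation law on the torus of dimension $d\geq2$, without viscosity or damping. The flux is a genuinely nonlinear polynomial of any degree, and the forcing is additive, white in time, regular in space and acts on every Fourier mode. Our main result is that two solutions driven by the same noise approach each other in $L^1$ at the rate $\exp(-t^\gamma)$, for some $\gamma>0$. Consequently the equation has a unique invariant measure, which is carried by functions of bounded variation and is reached faster than any power of $t$. The multidimensional Burgers equation is covered in every dimension $d \geq 2$. The proof uses the noise first to remove the shocks, with an error that decreases superlinearly at each attempt, and then to create a single shock on which the difference of the two solutions cancels.
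\end{abstract}

\maketitle

\section{Introduction}

\subsection{Inviscid scalar conservation law with random forcing}

This paper deals with the long time behaviour of
\begin{equation}\label{SCL}
\dd u+\dv A(u)\,\dd t=\dd W(t),\qquad x\in\T^d=\R^d/\Z^d,\quad t\geq0,\quad d\geq2.
\end{equation}
The model case is the multidimensional Burgers flux $A(u)=(u^2/2,\dots,u^{d+1}/(d+1))$.

Boyaval, Martel and Reygner~\cite{BMR} proved that a finite-volume scheme approximates the invariant measure of the one-dimensional viscous version of~\eqref{SCL}. Their error estimate requires a flux with a small Lipschitz constant, because it relies on the decay in time of the difference of two solutions. For a general flux, the $L^1$ contraction property only says that this difference does not grow. Here we prove a rate of decay for~\eqref{SCL}, where none of the usual mechanisms is available: there is no viscosity, no variational formula, and no ordering of the characteristics.

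\subsubsection{Notations}
We write $\|\cdot\|_p$ for the $L^p$ norm, $L^1_0$ for the integrable functions with zero mean, $a=A'$, and $\|v\|_{\Lip}=\max(\|v\|_\infty,\|\nabla v\|_\infty)$. We fix an even integer $\p\geq\deg A$. For $v\in BV(\T^d)$, with $Dv=\nabla v\,\dd x+D^sv$, we set
\[
\V(v)=1+|Dv|(\T^d)+\|v\|_{\p}^{\p},\qquad \beta_L(v)=\int_{\T^d}(|\nabla v|-L)_+\dd x+|D^sv|(\T^d).
\]
Thus $\beta_L(v)=0$ if and only if $v$ is $L$-Lipschitz. Outside $BV$ we put $\V=+\infty$. We denote by $W_1$ the Wasserstein distance of order one associated with $\|\cdot\|_1$.

\subsubsection{Assumptions on the flux and the noise}

\begin{assumption}[On $A$]\label{ass:A}
The map $A:\R\to\R^d$ is polynomial, $A(0)=a(0)=0$, $a'(0)\neq0$, and the vectors $a'(\xi)$, $\xi\in\R$, span $\R^d$.
\end{assumption}

\begin{assumption}[On $W$]\label{ass:W}
We have $W=\sum_{k\in\Z^d\setminus\{0\}}g^kW^k$, where the $W^k$ are independent Brownian motions and $g^k=\sigma_k\mathsf e_k$. Here $(\mathsf e_k)$ is the real Fourier basis, $\sigma_k=\sigma_{-k}>0$, and $\sum_k\sigma_k|k|^3<+\infty$.
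\end{assumption}

The law of $W$ is invariant under translations, and its support in $C([0,T];C^3(\T^d))$ contains every smooth path with zero spatial mean that starts from $0$. We work with data of zero mean. A Galilean change of frame reduces any mean $\bar m$ with $a'(\bar m)\neq0$ to this case; for the Burgers flux, every mean is allowed.

\subsubsection{Results from~\cite{DV10,DV15}}
For $u_0\in L^1(\T^d)$, Equation~\eqref{SCL} has a unique kinetic solution. It is a Markov process with continuous paths in $L^1$, it conserves the mean, and it is the limit of the parabolic approximations. For two solutions with the same noise, $\|(u(t)-v(t))_+\|_1$ is almost surely nonincreasing. The function $f=\mathbf 1_{u>\xi}$ satisfies
\begin{equation}\label{kin}
\dd f+a(\xi)\cdot\nabla f\,\dd t=\partial_\xi\big(\mathfrak m-\tfrac12G^2\delta_{u=\xi}\,\dd t\big)+\delta_{u=\xi}\,\dd W,\qquad G^2=\sum_k(g^k)^2,
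\end{equation}
for a nonnegative random measure $\mathfrak m$.

\subsection{Main results}

\begin{theorem}[Synchronisation]\label{thm:sync}
Under Assumptions~\ref{ass:A} and~\ref{ass:W}, there exist $\gamma>0$ and $\mathsf C<+\infty$ such that any two solutions of~\eqref{SCL} with the same noise and with data $u_0,v_0\in L^1_0$ satisfy
\[
\forall t\geq0,\qquad \E\|u(t)-v(t)\|_1\leq\mathsf C\,\big(\V(u_0)+\V(v_0)\big)\exp(-t^\gamma).
\]
\end{theorem}

\begin{theorem}[Convergence to the invariant measure]\label{thm:mix}
Under the same assumptions, \eqref{SCL} has a unique invariant measure $\mu$ on $L^1_0$, and $\int\V\,\dd\mu<+\infty$. For every $u_0\in L^1_0$ the law of $u(t)$ converges to $\mu$, and, after increasing $\mathsf C$,
\[
W_1\big(\mathrm{Law}(u(t)),\mu\big)\leq\mathsf C\,\V(u_0)\exp(-t^\gamma).
\]
\end{theorem}

Since the rate beats every power of $t$, finite-time error bounds pass to the invariant measure with only a logarithmic loss.

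\begin{corollary}[Approximation of the invariant measure]\label{cor:num}
Let $h\in(0,1/2)$ and $\alpha,k>0$. Let $(u^h(t))_{t\geq0}$ be an adapted process in $L^1_0$ whose law $\mu^h$ does not depend on $t$, and let $u$ solve~\eqref{SCL} from $u^h(0)$. If $\E\V(u^h(0))\leq h^{-k}$ and $\E\|u^h(t)-u(t)\|_1\leq h^\alpha(1+t)^k$ for all $t$, then $W_1(\mu^h,\mu)\leq C_{\alpha,k}h^\alpha|\log h|^{k/\gamma}$.
\end{corollary}

\begin{remark}[What is not proved]
The exponent $\gamma$ is small and not explicit, and we do not reach exponential mixing. We use that all modes are forced. We do not check the hypotheses of Corollary~\ref{cor:num} for a particular scheme.
\end{remark}

Here is the idea of the proof. Suppose that $\|u-v\|_1=\e^{-n}$. The positive and negative parts of $u-v$ must be made to cancel, although they may be concentrated on tiny sets, among infinitely many small shocks. We use two cycles of controls. Each can be followed by the noise with a fixed positive probability, and each improves some quantity \emph{superlinearly}.

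The first cycle removes shocks. In dimension $d\geq2$ the characteristic flow can turn space around, so that a small perturbation feels the direction $a'(0)$ of the nonlinearity pointing successively in all directions. The corresponding Oleinik inequalities add up to a Lipschitz bound. They hold up to an error, and one cycle replaces $\beta=\beta_\eta(u)$ with $\beta^{1+\theta}$. The second cycle acts on Lipschitz solutions. It creates one shock, which sweeps up a part of $u-v$ and thereby integrates it along curves. By a Loomis--Whitney inequality, this replaces the volume $V$ occupied by that part with $cV^{1-1/d}$.

Only $O(\log n)$ cycles are needed, after which a last shock produces a cancellation. The distance is thus multiplied by $1-n^{-C}$ with probability $n^{-C}$, which leads to a stretched exponential.

\subsection{Review of literature}
For the one-dimensional Burgers equation, the invariant measure was constructed by E, Khanin, Mazel and Sinai~\cite{EKMS}. Exponential convergence was proved in~\cite{Bor18}, and in~\cite{IKZ} for convex Hamilton--Jacobi equations in any dimension. These works use the Lax--Oleinik formula, which has no counterpart for~\eqref{SCL}.

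The closest result is due to Debussche and Vovelle~\cite{DV15}. For non-degenerate fluxes and a more general noise than ours, they prove existence of an invariant measure if $|a'(\xi)|\leq C(1+|\xi|)$, and uniqueness if $a'$ is bounded. They give no rate. Rates are known in other settings: with a random flux, where the limit is a constant~\cite{GS17}, and with Dirichlet boundary conditions~\cite{DZZ,DR}. For ergodicity with viscosity, see~\cite{MR,PS}. We know of no published rate for~\eqref{SCL} in dimension $d\geq2$.

Several ingredients adapt known ideas. Gassiat and Gess~\cite{GG} obtained two-sided Oleinik bounds from a Hamiltonian that changes sign in time, and Hoff~\cite{Hof} studied Oleinik's condition in several variables. The use of De Giorgi's iteration for conservation laws is due to Silvestre~\cite{Sil}, and to Golding~\cite{Gol} near Lipschitz solutions. Our averaging lemma is a variant of those in~\cite{LPT,DV15}. Non-planar scalar shocks were studied by Serre~\cite{Ser}, and controllability on groups of diffeomorphisms in~\cite{AC,AK}. Lemma~\ref{lem:LW} is a form of the Loomis--Whitney inequality~\cite{LW}, proved by Christ's method of refinements~\cite{Chr}.

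\subsection{Outline of the paper and comments on the presentation}
Section~\ref{s:prelim} collects the tools. The two cycles are constructed in Sections~\ref{s:clean} and~\ref{s:cancel}, and the main results are deduced in Section~\ref{s:proof}. Auxiliary proofs are given in the appendices.

Assumptions~\ref{ass:A} and~\ref{ass:W} are always in force. The letters $c,C$ denote positive constants, which may depend on the objects already fixed. Successive stages of a construction are chained by the Markov property, and at each stage time and the noise restart from $0$. Up to translations, controls are chosen from finite lists according to the current state. Their durations are made equal by waiting.

\section{Preliminary results}\label{s:prelim}

\subsection{Pathwise formulation and programs}
For $W\in C([0,T];C^3)$, the function $z=u-W$ solves
\begin{equation}\label{z}
\partial_tz+\dv A(z+W)=0.
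\end{equation}
The characteristics are the integral curves, in $(x,\xi)\in\R^{d+1}$, of the divergence-free field
\[
K(t,x,\xi)=\big(a(\xi+W),\,-a(\xi+W)\cdot\nabla W\big).
\]
Whenever we use~\eqref{z}, $z$ lies between bounded barriers, namely Lipschitz solutions or functions $\pm(R+Ct)$. The parabolic approximations are then bounded too, so $z$ is the Kruzhkov solution. We freely use comparison with sub- and supersolutions, local $L^1$ contraction and finite speed of propagation~\cite{Kru}. The difference of two solutions satisfies
\begin{equation}\label{cont}
\partial_t(u-v)+\dv\big(B(u,v)(u-v)\big)=0,\qquad B(u,v)=\int_0^1a(v+s(u-v))\dd s.
\end{equation}

\begin{definition}[Program]
A \emph{program} is a smooth function $u^*$ on $[0,T]\times\T^d$ with zero spatial mean, which vanishes near $t=0$. Its \emph{flow} is the flow of $a(u^*)$, and its \emph{control} is $W^*(t)=u^*(t)+\int_0^t\dv A(u^*)\dd s$. The noise \emph{$\eps$-follows} the program if $\sup_{t\leq T}\|W-W^*\|_{C^3}\leq\eps$. This event has positive probability.
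\end{definition}

A Lipschitz solution is obtained by transporting the graph of the datum along $K$. The flow of $K$ depends continuously on $W$ in $C^1$, which gives the following standard facts.

\begin{lemma}[Lipschitz solutions near a program]\label{lem:lip}
Given a program, there is $C$ such that for every $\theta>0$ the following holds with some $\eps>0$. If the noise $\eps$-follows the program and $\|u_0\|_{\Lip}\leq\eps$, then $\|u(t)-u^*(t)\|_{\Lip}\leq\theta$ on $[0,T]$. For two such solutions, the flow of $B(u,v)$ is $\theta$-close in $W^{1,\infty}$ to the flow of the program. Solutions and flows depend in a $C$-Lipschitz way, for the uniform norm, on $u_0,v_0\in L^\infty$ and $W\in C([0,T];C^3)$ in this range.
\end{lemma}

By comparison, a solution whose datum is within $\sigma\leq\eps/2$ of a datum of Lipschitz norm at most $\eps/2$ stays within $C\sigma$ of the corresponding Lipschitz solution.

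\subsection{Controllability of the flow}
Let $\mathcal G$ be the group of diffeomorphisms of $\T^d$ generated by the flows of smooth vector fields.

\begin{lemma}[Controllability]\label{lem:control}
Every element of $\mathcal G$ is a $C^1$ limit of maps $\mathsf t\circ X_T$, where $\mathsf t$ is a translation and $X_T$ is the final flow of a program that vanishes near $T$.
\end{lemma}

\begin{proof}
These limits form a semigroup. Let $\mathcal F$ be the set of smooth vector fields whose flows at positive times belong to it. By Trotter's formula, $\mathcal F$ is a convex cone. It is closed under $C^2$ convergence, invariant under translations, and contains the constants. It contains $a(\psi)$ for every smooth $\psi$ with zero mean: switch $\psi$ on and off quickly. If $V\in\mathcal F$, then
\[
-V=\lim_{r\to0}\frac1{|B_r|}\Big(\int_{\T^d\setminus B_r}V(\cdot-y)\dd y-\int_{\T^d}V\Big)\in\mathcal F,
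\]
so $\mathcal F$ is a vector space. Differentiating in $\psi$, we get $a'(\psi)\phi\in\mathcal F$ for all $\psi,\phi$ with zero mean. Let $\phi$ be supported in a small ball and let $\psi$ equal a constant $\xi$ on this ball. Then $a'(\xi)\phi\in\mathcal F$. The vectors $a'(\xi)$ span $\R^d$, and such $\phi$ span the smooth functions with zero mean. Hence $\mathcal F$ contains all smooth fields.
\end{proof}

\subsection{Cone estimates}
To a $BV$ solution of~\eqref{z} we associate the normal to its graph, $P=(-Dz,1)$. This is a vector measure, and convex positively homogeneous functions of $P$ have their usual meaning. We write $DK$ for the Jacobian matrix of $K$ in $(x,\xi)$.

\begin{lemma}[Cone estimates]\label{lem:cone}
Let $z$ solve~\eqref{z} on $[0,T]\times\R^d$, with $z(0)\in BV_{\rm loc}$, and lie between Lipschitz solutions $z_-\leq z_+$. Let $X(t)$ be a $C^1$ curve and let $\dot\Phi=M(t)\Phi$, $\Phi(0)=I$, with $|\Phi^{\pm1}|\leq C_0$. Put $r(t)=r\e^{\Lambda(T-t)}$ and $B_t=B(X(t),2r(t))$. Assume that for $x\in B_t$ and $\xi$ in a neighbourhood of $[z_-(t,x),z_+(t,x)]$,
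\[
|a(\xi+W)-\dot X|\leq\Lambda r(t),\qquad |DK-M|\leq\varepsilon .
\]
Let $|N|\leq1$, $\kappa\in(0,1]$, $e=C_0^2\varepsilon$ and $C_1=2(C_0+1)/\kappa$, and assume $C_1eT\leq1$. Set $\tilde P=\Phi^\top P$ and $\mathcal D=\int_{B_0}(\kappa|P(0)|-N\cdot P(0))_+$.
\begin{itemize}
\item[(i)] For $t\leq T$, $\int_{B(X(t),r)}\big((\kappa-2et)|\tilde P|-N\cdot\tilde P\big)_+\leq\mathcal D$. For a family of data $z(0)+h$ enclosed by the barriers, the same holds, after integration in $h$, with $|P|$ and $|\tilde P|$ replaced by $|(P,\partial_hz)|$ and $|(\tilde P,\partial_hz)|$.
\item[(ii)] For $t_0\in[0,T]$, the vector $V=\Phi(T)\big(\Phi(t_0)^{-1}e_{d+1}+C_1e(T-t_0)N\big)$ satisfies
\[
\int_{B(X(T),r)}\big(V\cdot P(T)\big)_-\leq C_1eT\,\mathcal D .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We mollify the datum and add $\nu\Delta z$ to~\eqref{z}. For small $\nu$ the solution stays in the given neighbourhood of the barriers, and it is bounded in $BV_{\rm loc}$ uniformly in $\nu$. By lower semicontinuity it suffices to prove the estimates up to $o(1)$ as $\nu\to0$.

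Let $\mathcal Lq=\partial_tq+\dv(a(u)q)-\nu\Delta q$. Differentiating the equation and using $\dv K=0$, we find
\begin{equation}\label{LP}
\mathcal LP=-DK^\top P,\qquad\mathcal L\,\partial_hz=0 .
\end{equation}
Hence $\mathcal L\tilde P=E\tilde P$, with $|E|\leq e$ on $B_t$. For $\Psi(t,\cdot)$ convex and positively homogeneous, it follows that $\mathcal L\Psi(\tilde P)\leq\partial_t\Psi+\nabla\Psi\cdot E\tilde P$. Let $\zeta=\chi(|x-X(t)|/r(t))$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\partial_t\zeta+a(u)\cdot\nabla\zeta\leq0$, and the terms containing $\nu\Delta\zeta$ tend to $0$.

For $\Psi=((\kappa-2et)|\tilde P|-N\cdot\tilde P)_+$ we get $\mathcal L\Psi\leq0$ on $B_t$, so $\int\zeta\Psi\leq\mathcal D+o(1)$. The same computation applies with the additional component $\partial_hz$. This proves (i).

For (ii), let $q=(\Phi(t_0)^{-1}e_{d+1}+C_1e(t-t_0)N)\cdot\tilde P$, so that $q(t_0)=1$. Since $N\cdot\tilde P\geq\frac\kappa2|\tilde P|-\Psi$, we have
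\[
\mathcal Lq\geq e\big(C_1N\cdot\tilde P-(C_0+1)|\tilde P|\big)\geq-C_1e\Psi .
\]
Thus $\mathcal Lq_-\leq C_1e\Psi$, and we integrate against $\zeta$.
\end{proof}

With $N=e_{d+1}$ and $\kappa=(1+L^2)^{-1/2}$, we have $(\kappa|P|-N\cdot P)_+\leq(|Dz|-L)_+$. This relates $\mathcal D$ to $\beta_L$.

\subsection{Impulses}
Let $\psi$ be smooth with zero mean. An \emph{impulse $\psi$} of accuracy $\theta\leq1$ and duration $\tau$ is the event
\[
\sup_{t\leq\tau}\|W(t)\|_{C^3}\leq\|\psi\|_{C^3}+1,\qquad\|W(\tau)-\psi\|_{C^3}\leq\theta .
\]

\begin{lemma}[Impulses]\label{lem:imp}
Fix $\psi,\theta,L,R$. For all small $\tau$, the following holds on this event, for data bounded by $R$.
\begin{itemize}
\item[(i)] $\beta_{2L+\theta}(u(\tau)-\psi)\leq C_L\beta_L(u_0)$.
\item[(ii)] $\|u(\tau)-\psi-\bar u\|_\infty\leq\|u_0-\bar u\|_\infty+2\theta$ for every $L$-Lipschitz $\bar u$ bounded by $R$.
\item[(iii)] Two solutions with $L$-Lipschitz data stay Lipschitz, their uniform distance at most doubles, and the flow of $B(u,v)$ is $\theta$-close to the identity in $W^{1,\infty}$.
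\end{itemize}
\end{lemma}

\begin{proof}
On bounded sets, $K$ and $DK$ are bounded independently of $\tau$. So the flow of $K$ is within $O(\tau)$ of the identity in $C^1$, which gives (iii), and (ii) follows by comparison. For (i), apply Lemma~\ref{lem:cone}(i) on a ball covering the torus, with $M=0$, $N=e_{d+1}$ and $\kappa=(1+L^2)^{-1/2}$, and use that $e\tau\to0$.
\end{proof}

By the Arzel\`a--Ascoli theorem, there is a finite list of smooth $L$-Lipschitz functions $\psi$ with zero mean such that every $L$-Lipschitz $\bar u$ satisfies $\|\bar u+\psi\|_\infty\leq\theta+|\int\bar u|$ for one of them. We call the corresponding impulse a \emph{flattening} of $\bar u$. It makes the amplitude as small as we wish, up to the mean, and only multiplies the Lipschitz constant by a fixed factor.

\subsection{Stochastic estimates}
The next two statements are proved in Appendix~\ref{app:sto}.

\begin{prop}[From $L^1$ to $L^\infty$]\label{prop:DG}
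For every $R$ there are $\theta_0,m_0>0$ and times $t_m\leq m^{\theta_0}$ with the following property. If $u_0$ and $\bar u$ are bounded by $R$, $\bar u$ is $1$-Lipschitz and $\|u_0-\bar u\|_1\leq m\leq m_0$, then $\|u(t_m)-\bar u\|_\infty\leq m^{\theta_0}$ with probability at least $1-m^{\theta_0}$.
\end{prop}

\begin{prop}[Moments and return to small data]\label{prop:return}
For $u_0\in L^1_0$ with $\V(u_0)<+\infty$, we have $\E\|u(1)\|_\p^\p\leq\frac12\|u_0\|_\p^\p+C$ and, for $t\leq T$,
\begin{equation}\label{growth}
\E\|u(t)\|_\p^\p+\E\big(|Du(t)|(\T^d)-|Du_0|(\T^d)\big)_+\leq C_T(1+\|u_0\|_\p^\p).
\end{equation}
Moreover, for every $\sigma>0$ there are $T,q>0$ such that, for any two such data, with probability at least $q$ both solutions satisfy $\|u(T)\|_\infty\leq\sigma$ and $|Du(T)|(\T^d)\leq C\V(u_0)$. The constant $C$ does not depend on $\sigma$.
\end{prop}

\section{Removal of the shocks}\label{s:clean}

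\subsection{Statement of the main arguments}

The first statement is deterministic. Its essential feature is the factor $\sigma$ in~\eqref{relax}.

\begin{prop}[Relaxation]\label{prop:relax}
Let $\eta,\theta>0$ and $\Gamma\in\mathcal G$. There is a program, vanishing on $[0,24]$ and near its final time $T$, whose final flow is $\theta$-close to a translate of $\Gamma$, with the following property. For every $L$ there are $\eps,C>0$ such that, if the noise $\eps$-follows the program, $\|\bar u_0\|_{\Lip}\leq\eps$ and $\|u_0-\bar u_0\|_\infty\leq\sigma\leq\eps$, then
\begin{equation}\label{relax}
\|u(T)\|_\infty\leq\eta,\qquad\beta_\eta(u(T))\leq C\sigma\,\beta_L(u_0).
\end{equation}
If $u_0$ is $L$-Lipschitz, $\|u_0\|_\infty\leq\eps/2$ and $0\leq h\leq\eps/2$, the solution from $u_0+h$ is within $Ch$ of $u$ at time $T$.
\end{prop}

We call this a \emph{relaxation from $L$ to $\eta$}. The diffeomorphism $\Gamma$ will only matter in Subsection~\ref{ss:overlap}.

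\begin{corollary}[Lyapunov function]\label{cor:lyap}
For $u_0\in L^1_0$, we have $\E\V(u(t))\leq C\e^{-ct}\V(u_0)+C$.
\end{corollary}

\begin{prop}[Lipschitz approximation]\label{prop:clean}
Let $\eta,\eps_1,\mathsf B>0$. There is $C$ such that for $n\geq2$ and $\V(u_0)+\V(v_0)\leq\mathsf B$, $u_0,v_0\in L^1_0$, the following holds with probability at least $n^{-C}$, at a deterministic time not exceeding $C\log n$. We have $\|u-v\|_1\leq\eps_1$, and each of $u,v$ is within $\e^{-3n}$ in $L^1$ of a function with zero mean and Lipschitz norm at most $\eta$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:relax}}

\emph{Step 1: the program.} Since $d\geq2$ and $a'(0)\neq0$, for every $x\in\T^d$ and every unit vector $\mathsf n$ there is $\Gamma'\in\mathcal G$ with $\mathsf n\cdot D\Gamma'(x)^{-1}a'(0)>0$. By compactness, finitely many diffeomorphisms $\Gamma_1,\dots,\Gamma_J$ suffice for all $(x,\mathsf n)$. This property survives small $C^1$ perturbations and composition on the left with translations.

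The program first waits, that is $u^*=0$, for a time $24$. Then, for $j=1,\dots,J$, it brings its flow close to a translate of $\Gamma_j$ by Lemma~\ref{lem:control}, and waits for a time $\tau^{J+1-j}$. Finally it brings its flow close to a translate of $\Gamma$. The flow does not move while the program waits. The moves do not depend on the large parameter $\tau$.

\emph{Step 2: the linearised flow.} Let $F(t)$ be the derivative of the flow at a point $x$. Let $(v,\mu)$ be a tangent vector in the variables $(x,u)$, transported along the characteristic from $x$, and put $\omega=\mu-\nabla u^*\cdot v$. Then
\[
\dot\omega=-(a'(u^*)\cdot\nabla u^*)\,\omega,\qquad\dot v=a'(u^*)(\omega+\nabla u^*\cdot v).
\]
So $\omega\det F$ is constant, and the vertical vector at time $t_0$ is sent at time $T$ to a positive multiple of $(v_{t_0},1)$, where
\[
v_{t_0}=\det F(T)\,F(T)\int_{t_0}^T\frac{F^{-1}a'(u^*)}{\det F}\dd t .
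\]
Let $t_j$ be the start of the wait of length $\tau^{J+1-j}$. For $t_0=t_j$ the integral equals $\tau^{J+1-j}b_j+O(\tau^{J-j})$, with $b_j=F(t_j)^{-1}a'(0)/\det F(t_j)$. By Step 1, $\max_j\mathsf n\cdot b_j\geq c$ for all $x$ and all unit $\mathsf n$. Hence, for large $\tau$, the convex hull of the $v_{t_j}$ contains the ball $B(0,c'\tau)$. We fix $\tau$ so that it contains $B(0,2\rho)$, with $\rho=2\sqrt d/\eta$.

\emph{Step 3: the estimate.} Let $\bar u=\bar z+W$ be the solution from $\bar u_0$ and let $X$ be one of its characteristics. We apply Lemma~\ref{lem:cone} with
\[
M(t)=DK\big(t,X(t),\bar z(t,X(t))\big),\qquad r=\sigma,\qquad N=e_{d+1},\qquad\kappa=(1+L^2)^{-1/2}.
\]
The barriers are the solutions from $\bar u_0\pm\sigma$. By Lemma~\ref{lem:lip}, they stay within $C\sigma$ of $\bar u$. So the hypotheses hold with a constant $\Lambda$ and with $\varepsilon=C\sigma$.

For small $\eps$, the matrix $\Phi$ is close to the one of Step 2. Write the vectors $V$ of Lemma~\ref{lem:cone}(ii), for $t_0=t_1,\dots,t_J$, in the variables $(x,u)$ at $X(T)$. Every $(v,1)$ with $|v|\leq\rho$ is then a combination of them with bounded nonnegative coefficients. Therefore
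\[
\int_{B(X(T),\sigma)}\Big(1-v\cdot\big(Dz(T)+\nabla W(T,X(T))\big)\Big)_-\leq C\sigma\int_{B(X(0),C\sigma)}(|Du_0|-L)_+ .
\]
We take $v=\pm\rho e_i$ and note that $\nabla W$ varies by at most $C\sigma$ on the ball. For small $\eps$, the right-hand side thus bounds $\int_{B(X(T),\sigma)}(|Du(T)|-\eta)_+$, up to a constant. Cover the torus by such balls with bounded overlap. The flow of $\bar u$ is bi-Lipschitz, so the initial balls also have bounded overlap. Summing gives the second estimate in~\eqref{relax}. The first one follows from the barriers.

For the last assertion, take $\bar u_0=0$ and $\sigma=\eps$, and use the second part of Lemma~\ref{lem:cone}(i) with $\kappa=(2+L^2)^{-1/2}$. Then $\mathcal D=0$, so $|\partial_hz|\leq C|P|$ at time $T$. At that time $P$ is bounded, by~\eqref{relax}.\qed

\subsection{Proofs of Corollary~\ref{cor:lyap} and Proposition~\ref{prop:clean}}

We apply Proposition~\ref{prop:return} with a very small amplitude, and then a relaxation from $1$ to $\eta$ with $\bar u_0=0$, followed closely enough. This shows that for all $\eta,\sigma>0$ there are $T,q>0$ such that, with probability at least $q$, both solutions satisfy
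\begin{equation}\label{start}
\|u(T)\|_\infty\leq\sigma,\qquad\beta_\eta(u(T))\leq\sigma\V(u_0).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:lyap}]
Take $\eta=1$ and $\sigma=1/4$. On the event~\eqref{start}, $|Du(T)|(\T^d)\leq1+\V(u_0)/4$. On its complement we use~\eqref{growth}. This yields
\[
\E|Du(T)|(\T^d)\leq(1-\tfrac34q)|Du_0|(\T^d)+C(1+\|u_0\|_\p^\p).
\]
Proposition~\ref{prop:return} also gives $\E\|u(t)\|_\p^\p\leq C2^{-t}\|u_0\|_\p^\p+C$. It remains to iterate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clean}]
Fix a relaxation $\mathrm R_1$ from $1$ to $1$. We may decrease $\eta$ and $\eps_1$, so we assume that $\eta\leq1/2$ and that $\eta$ is smaller than the threshold $\eps$ of $\mathrm R_1$. Fix a relaxation $\mathrm R_2$ from $4$ to $\eta/2$. Let $\mathcal C(\beta)$ be the set of pairs in $L^1_0$ with $\|u-v\|_1\leq\eps_1$ whose two members satisfy $\|u\|_\infty\leq\eta/2$ and $\beta_{\eta/2}(u)\leq\beta$.

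Let $(u,v)\in\mathcal C(\beta)$, and let $\bar u$ be the mollification of $u$ at scale $r$. We have $|\nabla\bar u|\leq\eta/2+C\beta r^{-d}$ and $\|u-\bar u\|_1\leq r(\eta/2+\beta)$. A suitable $r\simeq\beta^{1/d}$ gives
\begin{equation}\label{moll}
\|\bar u\|_{\Lip}\leq\eta,\qquad\|u-\bar u\|_1\leq m:=C\beta^{1/d}.
\end{equation}
We define $\bar v$ in the same way. For $\beta\leq\beta_0$ small, we run the following cycle.
\begin{enumerate}
\item Wait for the time $t_m$. Use Proposition~\ref{prop:DG} and Lemma~\ref{lem:imp}(i) with $\psi=0$. With probability at least $1/2$, we get $\|u-\bar u\|_\infty\leq\sigma:=m^{\theta_0}$ and $\beta_1(u)\leq C\beta$, and likewise for $v$.
\item Follow $\mathrm R_1$. Then $\beta_1(u)\leq C\sigma\beta$, and $u$ is uniformly within $C\sigma$ of a $1$-Lipschitz function. The same holds for $v$. These two Lipschitz functions are within $\eps_1+C\sigma$ in $L^1$, hence uniformly close.
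\item Flatten one of them. If $\eps_1$ and $\beta_0$ are small, both $u$ and $v$ then have amplitude below the threshold of $\mathrm R_2$, and $\beta_4\leq C\sigma\beta$.
\item Follow $\mathrm R_2$, with $\bar u_0=0$ in Proposition~\ref{prop:relax}.
\end{enumerate}
The cycle has bounded duration, and probability at least $c$, independently of $\beta$. It ends in $\mathcal C(C\sigma\beta)$, which is contained in $\mathcal C(\beta^{1+\theta_0/(2d)})$ if $\beta_0$ is small.

By~\eqref{start}, we reach $\mathcal C(\beta_0)$ with a probability bounded below in terms of $\mathsf B$. After $O(\log n)$ cycles, $\beta$ is so small that $m\leq\e^{-3n}$ in~\eqref{moll}.
\end{proof}

\section{Cancellation on a shock front}\label{s:cancel}

\subsection{Statement of the main arguments}

We follow a solution $\uu$ and two solutions $u_1,u_2\geq\uu$. The aim is to make the nonnegative functions $u_1-\uu$ and $u_2-\uu$ overlap.

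\begin{definition}[The class $\mathcal K$]
Given $\eta,\eps_1>0$, a triple $(\uu,u_1,u_2)$ belongs to $\mathcal K(m_1,\ell_1;m_2,\ell_2)$ if $\|\uu\|_{\Lip}\leq\eta$, $|\int\uu|\leq\eps_1$, and there are $\eta$-Lipschitz functions $f_1,f_2$ with
\[
0\leq f_i\leq\min(u_i-\uu,\ell_i),\qquad\int f_i=m_i .
\]
\end{definition}

The ratio $m_i/\ell_i\leq1$ measures the volume occupied by $f_i$. For an increment $f\geq0$, we denote by $u^f$ the solution from $\uu+f$. By comparison, $u^{f_i}\leq u_i$ at all times.

\begin{prop}[Spreading]\label{prop:spread}
There are $\eta,c,T>0$ such that the following holds whenever $\eps_1,\ell_1,\ell_2$ are small enough. A triple in $\mathcal K(m_1,\ell_1;m_2,\ell_2)$ belongs at time $T$, with probability at least $c$, to
\[
\mathcal K\big(cm_1,\ \ell_1(m_1/\ell_1)^{1/d};\ cm_2,\ \ell_2\big).
\]
\end{prop}

\begin{prop}[Overlap]\label{prop:overlap}
With the same $\eta$, for every $c_0>0$ there are $c,T>0$ such that the following holds whenever $\eps_1,\ell_1,\ell_2$ are small enough. For a triple in $\mathcal K(m_1,\ell_1;m_2,\ell_2)$ with $m_i\geq c_0\ell_i$, we have with probability at least $c$
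\[
\int(u_1\wedge u_2-\uu)(T)\geq c\min(m_1,m_2).
\]
\end{prop}

The first proposition uses the next lemma, which is proved in Appendix~\ref{app:LW}. We identify a pushforward $\pi_\#f$ with its density.

\begin{lemma}[Loomis--Whitney inequality]\label{lem:LW}
There are $\vartheta_d,C_d>0$ with the following property. For $j=1,\dots,d$, let $\Theta_j-\mathrm{id}$ be $\vartheta_d$-Lipschitz on $\R^d$, and let $\pi_j$ be $\Theta_j$ with its $j$-th coordinate deleted. If $0\leq f\leq\ell$ and $\int f=m$, then for some $j$,
\[
\int\min\big(\pi_{j\#}f,\ C_d\,\ell^{1-1/d}m^{1/d}\big)\geq\frac m{2d}.
\]
\end{lemma}

\subsection{Sweeping by a weak shock}

We choose orthonormal coordinates $x=(x_1,y)$, and rescale time, so that $a'(0)=e_1$. The rescaling $u(t,x)\mapsto u(t,\Delta x)/\Delta$ turns the flux into $\Delta^{-2}A(\Delta\,\cdot)$, which tends to $e_1\xi^2/2$ as $\Delta\to0$. We first work in the rescaled variables, on $\R^d$.

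Let $\psi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Let $\psi=\psi_0-\eta'\arctan$, where $\eta'>0$ is a small constant fixed in the proof. Let $Q=[7,8]\times[-1,1]^{d-1}$.

\begin{lemma}[Sweeping]\label{lem:sweep}
There is $C$ such that the following holds for all small $\eps$. Assume that the flux is $\eps$-close to $e_1\xi^2/2$ in $C^3([-3,3])$, that $\sup_{t\leq24}\|W\|_{C^3}\leq\eps$, and that $\|\uu_0-\psi(x_1)\|_{\Lip}\leq\eps$. To each $f\geq0$ supported in $Q$ with $\|f\|_{\Lip}\leq\eps$ one can associate $\pi_f:Q\to\R^{d-1}$, with $\|\pi_f-y\|_{\Lip}\leq C\eps$, in such a way that
\begin{equation}\label{sweep}
\int_{\R^d}\big(u^{f_1}\wedge u^{f_2}-\uu\big)(24)=\int_{\R^{d-1}}\min\big(\pi_{f_1\#}f_1,\pi_{f_2\#}f_2\big).
\end{equation}
For fixed $W$, the map $(\uu_0,f)\mapsto\pi_f$ is $C$-Lipschitz for the uniform norms.
\end{lemma}

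\begin{proof}
Let $u^-$ and $u^+$ be the solutions from $\uu_0-\psi_0+1$ and $\uu_0-\psi_0$. Up to time $24$ they are Lipschitz, within $C(\eta'+\eps)$ of $1$ and $0$ in Lipschitz norm, and $u^+\leq\uu\leq u^-$. We fix $\eta'$ so small that all speeds below are within $\vartheta=1/100$ of their values for the flux $e_1\xi^2/2$ and the constant states $0,\frac12,1$.

\emph{Step 1: monotonicity.} Let $\mathsf n=(1,y')$ with $|y'|\leq1$. We apply Lemma~\ref{lem:cone}(i) on $[0,8]$, with $X$ any fixed point of $\{x_1=0\}$, $r=10$, $M(v,\mu)=(\mu e_1,0)$ and $N=(\mathsf n,0)/2$. Here $\varepsilon=O(\eps)$ and $\Phi N=N$. As $\psi'\leq-c$ on $B_0$, we have $\mathcal D=0$ for some $\kappa>0$ independent of $\eps$. Hence $\mathsf n\cdot D\uu\leq-c<0$ in the strip $\{|x_1|<10\}$ for $t\leq8$. For the family of data $\uu_0+h$, $0\leq h\leq2\eps$, we also get
\begin{equation}\label{shift}
0\leq\partial_hz\leq-C\,\partial_1z\qquad\text{in this strip.}
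\end{equation}

\emph{Step 2: $\uu$ has a single front at time $8$.} Glue two ordered Lipschitz solutions along a graph $x_1=g(t,y)$ with $|\nabla_yg|\leq2$, the larger one on the left. The flux in the normal direction is convex. So the result is a subsolution if $\partial_tg$ is at most the Rankine--Hugoniot speed $B_1-B_y\cdot\nabla_yg$, and a supersolution if it is at least this speed.

Suppose that at some time $t<8$ we have $\uu=u^-$ for $x_1<g_-(y)$ and $\uu=u^+$ for $x_1>g_+(y)$, where $g_\pm$ are $1$-Lipschitz and $0\leq g_+-g_-\leq w$. This holds at $t=0$ with $g_-=-1$, $g_+=0$ and $w=1$. By Step 1, $\{\uu(t)>\frac12\}=\{x_1<g_0(y)\}$ with $g_0$ $1$-Lipschitz and $g_-\leq g_0\leq g_+$. Let $u^0$ be the solution equal to $\frac12$ at time $t$. At time $t+s$, set
\[
\gamma_1=g_-+(\tfrac34-\vartheta)s,\qquad\gamma_2=g_0+(\tfrac14-\vartheta)s,\qquad\bar\gamma=\tfrac12(\gamma_1+\gamma_2).
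\]
Consider the function equal to $u^-$ on the left of $\gamma_1\wedge\bar\gamma$, to $u^+$ on the right of $\gamma_2\vee\bar\gamma$, and to $u^0$ in between. It is a subsolution which starts below $\uu$. At $s=2w$ the middle region is empty, so $\uu=u^-$ on the left of $\frac12(g_-+g_0)+(\frac12-\vartheta)s$. Symmetrically, $\uu=u^+$ on the right of $\frac12(g_0+g_+)+(\frac12+\vartheta)s$.

Our supposition therefore holds at time $t+2w$, with width $w/2+4\vartheta w\leq3w/4$. We iterate. The times add up to $8$, so $\uu(8)$ consists of $u^-$ and $u^+$ glued along a $1$-Lipschitz graph $g(8,\cdot)$, with values in $[2,5]$. The supersolutions also show that $\uu=u^+$ on $\{x_1>5\}$ for $t\leq8$.

\emph{Step 3: transport of $f$.} Let $u^{+,f}$ be the Lipschitz solution from $\uu_0-\psi_0+f$. Up to time $24$, $u^{+,f}-u^+$ is supported in $\{6<x_1<9\}$. By uniqueness, $u^f=\uu+u^{+,f}-u^+$ for $t\leq8$.

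For $t\geq8$, transport the graph $g(8,\cdot)$ by the Lipschitz field $B(u^-,u^+)$, and also by $B(u^-,u^{+,f})$. This gives $2$-Lipschitz graphs $g$ and $g^f$ which satisfy the Rankine--Hugoniot condition. They are therefore the fronts of $\uu$ and $u^f$, and $g\leq g^f$. At time $24$ both lie beyond $x_1=9$, so that
\begin{equation}\label{sheet}
(u^f-\uu)(24)=(u^--u^+)\,\mathbf 1_{g<x_1<g^f}.
\end{equation}

By~\eqref{cont}, $u^f-\uu$ is transported by $B(u^{+,f},u^+)$ on the right of $g^f$, and by $B(u^-,u^+)$ on the left. The first field crosses $g^f$ transversally, from right to left. The second field leaves the left side invariant, by convexity of the normal flux and since $u^+\leq u^{+,f}$. So trajectories, and the times at which they hit $g^f$, are Lipschitz functions of the starting point. Let $\pi_f(x)$ be the $y$-coordinate at time $24$ of the trajectory from $x$. The $y$-components of both fields are $O(\eps)$ in $W^{1,\infty}$, which gives the bound on $\pi_f-y$.

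A smooth function of $y$ at time $24$, pulled back along the trajectories, is a Lipschitz test function for~\eqref{cont}. Hence $\pi_{f\#}f=\int(u^f-\uu)(24)\,\dd x_1$. By~\eqref{sheet}, for each $y$ the functions $(u^{f_i}-\uu)(24,\cdot,y)$, $i=1,2$, are ordered. This proves~\eqref{sweep}.

Finally, let $\uu_0$ and $f$ change by at most $h$. The Lipschitz states change by $O(h)$. So does $g(8,\cdot)$, by comparison and~\eqref{shift}. The same then holds for the later fronts, the hitting times and the trajectories.
\end{proof}

To use the lemma on the torus, fix $\psi_*\in C_c^\infty(\R^d)$ with zero mean and $|\psi_*|\leq2$, equal to $\psi(x_1)$ on $B(0,200)$. Put $\psi_\Delta=\Delta\psi_*(\cdot/\Delta)$. Its Lipschitz constant $L_*$ does not depend on $\Delta$. By finite speed of propagation, Lemma~\ref{lem:sweep} applies after rescaling, with increments supported in $\Delta Q$, as soon as $\Delta$ is small and $\uu_0-\psi_\Delta$, $f$ and $W$ are small in the rescaled norms.

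\subsection{Proof of Proposition~\ref{prop:spread}}

\emph{Step 1: choice of the constants.} Let $\theta$ be small compared with $\vartheta_d$ and with the threshold of Lemma~\ref{lem:sweep}. Choose rotations $R_j$ with $R_je_j=e_1$. By Lemma~\ref{lem:control}, there are programs $\mathrm P_1,\dots,\mathrm P_d$, ending at $0$, whose final flows have derivative $\theta$-close to $R_j$ near the origin. Choose $\eta\leq\theta$ such that Lemma~\ref{lem:lip} applies to them, with this $\theta$, for data of Lipschitz norm $2\eta$. Next fix a relaxation $\mathrm R$ from $L_*+1$ to $\eta/2$. Then fix $\Delta$ small enough for Lemma~\ref{lem:sweep}, and such that $10\Delta$ is below the threshold of $\mathrm R$. The accuracies of the impulses and of the noise are chosen after $\Delta$, and $\eps_1,\ell_1,\ell_2$ are small compared with all of these.

\emph{Step 2: the cycle.} Some ball of radius $\Delta/20$ carries a mass $cm_1$ of $f_1$. By translation we centre it at $0$. Let $f=\min(f_1,\eta(\Delta/10-|x|)_+)$, which equals $f_1$ on this ball since $\ell_1$ is small. For $j\in\{1,\dots,d\}$, let $G_j$ be the event that the noise does the following.
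\begin{enumerate}
\item It follows $\mathrm P_j$.
\item It performs an impulse, which is the sum of a flattening of $\uu$ and of a translate of $\psi_\Delta$. The translate is chosen so that the support of $u^f-\uu$ lies within $\Delta/4$ of the centre of the corresponding box $\Delta Q$.
\item It follows $\mathrm R$.
\end{enumerate}
We have $\P(G_j)\geq c$. Lemma~\ref{lem:sweep} applies during the initial wait of $\mathrm R$. Let $\pi$ be the flow of $B(u^f,\uu)$ over the first two stages, followed by the projection of that lemma. By Lemmas~\ref{lem:lip}, \ref{lem:imp} and~\ref{lem:sweep}, up to an isometry of $\R^{d-1}$, $\pi$ has the form $\pi_j$ of Lemma~\ref{lem:LW} on $B(0,\Delta/10)$. We extend $\Theta_j-\mathrm{id}$ to $\R^d$ by Kirszbraun's theorem.

Let $\ell'=\ell_1(m_1/\ell_1)^{1/d}$. We claim that for some $j$, \emph{every} path in $G_j$ satisfies
\begin{equation}\label{light}
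\int\min(\pi_\#f,C_d\ell')\geq\frac1{2d}\int f .
\end{equation}
Otherwise, we could pick in each $G_j$ a path for which this fails, and the $d$ resulting projections would contradict Lemma~\ref{lem:LW}. We work on this $G_j$.

\emph{Step 3: the new increments.} At the start of $\mathrm R$, introduce the increment $f'=\ell'\chi$, where $0\leq\chi\leq1$ is a cutoff function supported in $\Delta Q$ and equal to $1$ on most of it. Then $\pi_{f'\#}f'\geq c\ell'$ on the support of $\pi_\#f$. By~\eqref{sweep} and~\eqref{light},
\[
\int\big(u^f\wedge u^{f'}-\uu\big)\geq cm_1
\]
at time $24$ of $\mathrm R$. This integral is nondecreasing in time, by $L^1$ contraction and conservation of mass.

At the end of $\mathrm R$, Proposition~\ref{prop:relax} shows that $\uu$, $u^f$, $u^{f'}$ and $u^{f_2}$ have Lipschitz norm at most $\eta/2$. It also gives $u^{f'}-\uu\leq C\ell'$ and, with Lemmas~\ref{lem:lip} and~\ref{lem:imp}, $u^{f_2}-\uu\leq C\ell_2$. The mass of $u^{f_2}-\uu$ is still $m_2$. Small multiples of $u^f\wedge u^{f'}-\uu$ and of $u^{f_2}-\uu$ are the required increments.\qed

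\subsection{Proof of Proposition~\ref{prop:overlap}}\label{ss:overlap}

\emph{Step 1: a family of programs.} Let $p_1=(7.3,0)$ and $p_2=(7.7,0)$. Choose $\xi_1,\dots,\xi_d$ such that the $a'(\xi_j)$ form a basis. For $\lambda\in\R^{d-1}$ with $|\lambda|\leq1$, write $(0,\lambda)=\sum_j\mu_j(\lambda)a'(\xi_j)$. Take smooth $\chi_j(t)\geq0$ with integral $1$ and disjoint supports, and a smooth compactly supported $\xi(t)$ equal to $\xi_j$ on the support of $\chi_j$. Let $\dot X=a(\xi(t))$ with $X(0)=0$. Let $\varphi$ on $\T^d$ have zero mean and equal $1$ near $0$. Let $\phi\in C_c^\infty(\R^d)$ have zero mean, with $\phi=0$ on $B(p_1,0.1)$ and $\phi=1$ on $B(p_2,0.1)$. We set
\[
u^*_\lambda(t,x)=\xi(t)\,\varphi(x-X(t))+\kappa\Delta\sum_j\mu_j(\lambda)\chi_j(t)\,\phi\Big(\frac{x-X(t)}\Delta\Big),
\]
with $\kappa>0$ a small constant. In the coordinates $(x-X(t))/\Delta$, the flow fixes the points near $p_1$, and translates the points near $p_2$ by $\kappa(0,\lambda)+O(\Delta)$. We end the program by switching on $\psi_\Delta(\cdot-X)$ so quickly that the points move by much less than $\kappa\Delta$. Here $\Delta$ is chosen anew, small compared with $\kappa$.

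Let $H_\lambda$ be a high Fourier truncation of the control of this program, extended as a constant for a further time $24$. The $H_\lambda$ are bounded in the Cameron--Martin space of $W$, and Lipschitz in $\lambda$ with values in $C([0,T];C^3)$.

\emph{Step 2: overlap for well placed increments.} Let $\eta_1$ be small. Suppose that $\uu$, $f_1$ and $f_2$ have Lipschitz norm at most $\eta_1$, and that $f_i$ is supported within $\kappa\Delta/20$ of $\Delta p_i$. Suppose also that $f_i\leq\ell_i$ and that $m_i=\int f_i\geq c\ell_i$. Take the noise $\tilde W+H_\lambda$, with $\sup_t\|\tilde W\|_{C^3}\leq\eta_1$.

By Lemmas~\ref{lem:lip} and~\ref{lem:sweep}, the overlap at the final time is
\[
O(\lambda):=\int\big(u^{f_1}\wedge u^{f_2}-\uu\big)=\int\min(F_1^\lambda,F_2^\lambda),\qquad F_i^\lambda=\pi^\lambda_{i\#}f_i\leq C\ell_i .
\]
Here $\pi_i^\lambda$ is the flow of $B(u^{f_i},\uu)$ followed by the sweeping projection. For $x$ and $x'$ in the supports of $f_1$ and $f_2$, the same lemmas show that $\lambda\mapsto\pi_2^\lambda(x')-\pi_1^\lambda(x)$ is $C$-Lipschitz and within $\kappa\Delta/2$ of $\kappa\Delta\lambda$. By Brouwer's theorem, it vanishes at some $|\lambda|\leq1/2$. So it has modulus less than $r$ on a set of $\lambda$ of measure at least $cr^{d-1}$, for all small $r$. Since the densities are bounded, dominated convergence gives
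\[
\int\!\!\int F_1^\lambda F_2^\lambda\,\dd y\,\dd\lambda=\lim_{r\to0}\frac1{|B_r|}\iiint f_1(x)f_2(x')\mathbf 1_{|\pi_2^\lambda(x')-\pi_1^\lambda(x)|<r}\,\dd x\,\dd x'\,\dd\lambda\geq cm_1m_2 ,
\]
where $B_r$ is the ball of $\R^{d-1}$. With $m=\min(m_1,m_2)$, it follows that $\int O(\lambda)\dd\lambda\geq cm_1m_2/\max(\ell_1,\ell_2)\geq cm$. As $O\leq m$, we have $O(\lambda)\geq cm$ on a set of $\lambda$ of measure at least $c$.

Let $\mathcal E$ be the set of noise paths for which the overlap is at least $cm$. Integrating over $\tilde W$, we obtain $\int\P(W+H_\lambda\in\mathcal E)\dd\lambda\geq c$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\P(W+H_\lambda\in\mathcal E)\leq C\,\P(W\in\mathcal E)^{1/2}$. Hence $\P(W\in\mathcal E)\geq c$.

\emph{Step 3: placing the increments.} Start from a triple as in the statement. Since $m_2\geq c_0\ell_2$, there is $r_0>0$ such that no ball of radius $2r_0$ carries more than half of the mass of $f_2$. As $d\geq2$, any two distinct points are sent to $\Delta p_1$ and $\Delta p_2$ by some $\Gamma\in\mathcal G$. By compactness, there are a radius $r<r_0/2$ and a finite list of $\Gamma$ with the following property. For any two centres at distance at least $r_0$, some $\Gamma$ in the list sends the two balls of radius $2r$ within $\kappa\Delta/40$ of $\Delta p_1$ and $\Delta p_2$.

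We can find two such centres whose balls of radius $r$ carry masses $cm_1$ of $f_1$ and $cm_2$ of $f_2$. We localise the $f_i$ as in the proof of Proposition~\ref{prop:spread}. Then we flatten $\uu$, and follow a relaxation to $\eta_1/2$ whose final flow is close to a translate of the corresponding $\Gamma$. With sufficient accuracy, all the solutions stay uniformly close to the program. By finite speed of propagation, the supports of the increments then stay close to their images under its flow. By Proposition~\ref{prop:relax}, the increments end up bounded by $C\ell_i$. So, with probability at least $c$, we are in the situation of Step 2, up to a translation.\qed

\section{Proofs of the main results}\label{s:proof}

\subsection{Strict contraction}

\begin{prop}[Strict contraction]\label{prop:key}
For every $\mathsf B$ there are $C$ and $n_0$ such that the following holds for $n\geq n_0$. If $u_0,v_0\in L^1_0$, $\V(u_0)+\V(v_0)\leq\mathsf B$ and $\delta=\|u_0-v_0\|_1\geq\e^{-n}$, then
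\[
\E\|u(T_n)-v(T_n)\|_1\leq(1-n^{-C})\,\delta,\qquad T_n=C\log n .
\]
\end{prop}

\begin{proof}
Let $\eta$ and $c$ be given by Proposition~\ref{prop:spread}. Apply that proposition to the first increment and then to the second. Each ratio $V_i=m_i/\ell_i$ becomes at least $c^2V_i^{1-1/d}$, each mass is multiplied by $c^2$, and the $\ell_i$ do not increase. Starting from $V_i\geq\e^{-2n}$, after $O(\log n)$ such double cycles we have $V_i\geq c_0:=c^{2d}/2$. We use this $c_0$ in Proposition~\ref{prop:overlap}, and fix $\eps_1$ and $\ell_0\leq1$ small enough for both propositions.

By Proposition~\ref{prop:clean}, with probability $n^{-C}$ we reach a time at which $\|u-v\|_1\leq\eps_1$, and $u,v$ are within $\e^{-3n}$ of functions $u_1,u_2\in L^1_0$ of Lipschitz norm at most $\eta/2$. If the distance has been halved by then, we have the gain that we need. Otherwise $\delta'=\|u_1-u_2\|_1\geq\delta/3$. Put $\uu=u_1\wedge u_2$. With $f_i=\ell_0(u_i-\uu)$, the triple belongs to $\mathcal K(\ell_0\delta'/2,\ell_0;\ell_0\delta'/2,\ell_0)$.

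We run the $O(\log n)$ double cycles, and then apply Proposition~\ref{prop:overlap}. With probability $n^{-C}$, the solutions issued from these three functions satisfy $\int(u_1\wedge u_2-\uu)\geq n^{-C}\delta$. By conservation of mass,
\[
\|u_1-u_2\|_1=\delta'-2\int(u_1\wedge u_2-\uu).
\]
The $L^1$ contraction then gives $\|u-v\|_1\leq\delta+4\e^{-3n}-2n^{-C}\delta\leq(1-n^{-C})\delta$ for large $n$. In all other cases the distance does not increase. The total duration is $O(\log n)$, and we enlarge $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sync}}

Let $\mathcal U=\V(u)+\V(v)$. By Corollary~\ref{cor:lyap}, there is $C_1\geq1$ such that $\E\,\mathcal U(t)\leq\mathcal U(0)/100+C_1$ for all large $t$. We take $\mathsf B=100C_1$ in Proposition~\ref{prop:key}, and let $C$ be its constant. For large $n$, let $\mathcal U_k$ and $\delta_k$ be the values of $\mathcal U$ and $\|u-v\|_1$ at time $kT_n$. Let $N_k$ be the number of $j<k$ with $\mathcal U_j\leq\mathsf B$. The two sequences
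\[
\mathcal U_k\,50^{k-N_k}(2C_1)^{-N_k}\qquad\text{and}\qquad\delta_k\mathbf 1_{\delta_k\geq\e^{-n}}(1-n^{-C})^{-N_k}
\]
are supermartingales. Since $\mathcal U_k\geq1$, the first gives $\P(N_k\leq\theta k)\leq\mathcal U_0\e^{-k}$ for some $\theta>0$ depending only on $C_1$. The second then gives
\[
\E\delta_k\leq\e^{-n}+\delta_0\exp(-\theta kn^{-C})+\delta_0\,\mathcal U_0^{1/2}\e^{-k/2}.
\]
Note that $\delta_0\leq2\,\mathcal U_0^{1/2}$. For large $t$, choose $\gamma=1/(2C+4)$, $n=\lceil t^{2\gamma}\rceil$ and $k=\lfloor t/T_n\rfloor$. Then $kn^{-C}\geq ct^{4\gamma}/\log t$, and each term is at most a constant times $\mathcal U_0\exp(-t^\gamma)$. Bounded times are covered by the $L^1$ contraction.\qed

\subsection{Proofs of Theorem~\ref{thm:mix} and Corollary~\ref{cor:num}}

The semigroup is Feller on $L^1_0$, and the sublevel sets of $\V$ are compact. By Corollary~\ref{cor:lyap} and the Krylov--Bogoliubov theorem, there is an invariant measure $\mu$ with $\int\V\,\dd\mu<+\infty$. Integrating Theorem~\ref{thm:sync} against $\mu(\dd v_0)$ gives the rate. The set $\{\V<+\infty\}$ is dense in $L^1_0$, so by $L^1$ contraction the law of $u(t)$ converges to $\mu$ for every $u_0\in L^1_0$. In particular $\mu$ is unique.

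In the setting of Corollary~\ref{cor:num}, we get $W_1(\mu^h,\mu)\leq h^\alpha(1+t)^k+\mathsf Ch^{-k}\exp(-t^\gamma)$ for all $t$. We take $t^\gamma=(\alpha+k)|\log h|$.\qed

\appendix

\section{Proofs of the stochastic estimates}\label{app:sto}

Since we shall rescale the equation, we work on any flat torus whose nonzero frequencies have modulus at least $1$, with normalised Lebesgue measure. We fix a range of levels $[-R_0,R_0]$. The constants in Lemmas~\ref{lem:av} and~\ref{lem:DG} depend only on $d$, on $R_0$, on bounds for $G^2$ and for $a'$ on this range, and on the constants $C,b$ in
\begin{equation}\label{nondeg}
|\{\xi\in[-R_0,R_0]:|\omega+\mathsf k\cdot a(\xi)|\leq\eps|\mathsf k|\}|\leq C\eps^b\qquad(\omega\in\R,\ \mathsf k\in\R^d\setminus\{0\},\ \eps>0).
\end{equation}
This holds with $b=1/\deg a$, because $1,a_1,\dots,a_d$ are linearly independent polynomials.

It\^o's formula, in which the flux does not appear, gives for even $p$ and $t\leq1$
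\begin{equation}\label{ito}
\E\sup_{s\leq t}\|u(s)\|_p^{2p}\leq C_p(1+\|u_0\|_p^{2p}),\qquad\E\sup_{s\leq t}\|u^k(s)-k\|_p^p\leq C_p(t\sup G^2)^{p/2},
\end{equation}
where $u^k$ is the solution from the constant $k$. We denote by $\Pi_N$ a smooth projector on the frequencies of modulus less than $2N$.

\subsection{Averaging and De Giorgi iteration}

\begin{lemma}[Averaging]\label{lem:av}
Let $\psi$ be supported in $[k,k']\subset[-R_0,R_0]$, with $|\psi|+|\psi'|\leq\mathsf K$ and $\mathsf K\geq1$. Let $T\leq1$, $g=\int\psi\mathbf 1_{u>\xi}\dd\xi$ and
\[
\mathfrak M=\E\|(u_0-k)_+\|_1+\E\int_0^T|\{u>k\}|\dd t .
\]
There is $s>0$ such that for dyadic $N\geq1$ we can write $g=\Pi_Ng+g_1+g_2$ for $t\in[N^{-3/4},T]$, with
\[
\E\|g_1\|_{L^1_{t,x}}+\E\|g_2\|^2_{L^2_{t,x}}\leq C\mathsf K^2N^{-s}\mathfrak M .
\]
\end{lemma}

\begin{proof}
Test~\eqref{kin} with $\min((\xi-k)_+,k'-k)$. This shows that the measure $\mathfrak m-\frac12G^2\delta_{u=\xi}$ has expected total variation at most $C\mathfrak M$ on the levels $[k,k']$.

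Let $\rho_n$ be the Littlewood--Paley kernel at a dyadic frequency $n\geq N$, and let $\tau=n^{-3/4}$. For $t'\in[0,\tau]$, test~\eqref{kin} on $[t-t',t]$ with $\varphi(r,x',\xi)=\psi(\xi)\rho_n(x-x'-(t-r)a(\xi))$, and average over $t'$. The kernel $\partial_\xi\varphi$ has $L^1$ norm at most $C\mathsf Kn\tau$. We obtain $\rho_n*g$ as a sum of three terms.

The term coming from the measure has expected $L^1_{t,x}$ norm at most $C\mathsf Kn\tau^2\mathfrak M=C\mathsf Kn^{-1/2}\mathfrak M$. In the martingale term, we write $\varphi(r,x',u)=\int\partial_\xi\varphi\,f\,\dd\xi$. By It\^o's isometry, its expected squared $L^2_{t,x}$ norm is at most $C\mathsf K^2(n\tau)^2\tau\mathfrak M=C\mathsf K^2n^{-1/4}\mathfrak M$. The last term is
\[
\frac1\tau\int_0^\tau\!\!\int\psi(\xi)\,(\rho_n*f)(t-t',x-t'a(\xi),\xi)\,\dd\xi\,\dd t'.
\]
In the Fourier variables $(\omega,\mathsf k)$, the time average is a multiplier bounded by $\min(1,2/(\tau|\omega+\mathsf k\cdot a(\xi)|))$. By the Cauchy--Schwarz inequality in $\xi$ and~\eqref{nondeg}, the expected squared $L^2_{t,x}$ norm of this term is at most $C\mathsf K^2(n\tau)^{-b}\mathfrak M$. We sum over $n$.
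\end{proof}

\begin{lemma}[De Giorgi iteration]\label{lem:DG}
There are $p,\theta,m_0>0$ and times $t_m\leq m^\theta$ with the following property. If $|k|\leq R_0-1$, $\|(u_0-k)_+\|_1\leq m\leq m_0$ and $\|u_0\|_p\leq m^{-\theta}$, then $u(t_m)\leq k+m^\theta$ with probability at least $1-m^\theta$. The symmetric lower bound holds too.
\end{lemma}

\begin{proof}
Let $\theta'=s/(20d)$, with $s\leq1$. Let $\alpha=\theta'/9$, $\eps=m^\alpha$, $\tau=m^{4\alpha}$ and $N\simeq m^{-1/(2d)}$. We describe one step, assuming only $\|u_0\|_p\leq m^{-\theta'}$, with $p$ large.

By comparison with $u^k$ and~\eqref{ito}, we have $\sup_{t\leq\tau}\|(u-k-\eps)_+\|_1\leq m+Z$, where $\E Z\leq C_p\tau^{p/2}\eps^{1-p}\leq m^4$. Apply Lemma~\ref{lem:av} on $[0,\tau]$, with $\psi\geq0$ of integral $1$ supported in $[k+2\eps,k+3\eps]$. Then $\mathsf K=C\eps^{-2}$ and $\mathfrak M\leq Cm/\eps$. On $\{Z\leq m\}$, we have $|\Pi_Ng|\leq CN^dm/\eps\leq1/3$, whereas $g=1$ on $\{u>k+3\eps\}$. Since $N^{-3/4}\leq\tau/2$, we deduce that
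\[
\E\int_{\tau/2}^\tau|\{u>k+3\eps\}|\dd t\leq C\eps^{-5}N^{-s}m+m^3 .
\]
So there is a time $t'\leq\tau$ with $\E|\{u(t')>k+3\eps\}|\leq Cm^{1+9\theta'}$. By H\"older's inequality and~\eqref{ito}, $\E\|(u(t')-k-3\eps)_+\|_1\leq m^{1+4\theta'}$. A second comparison gives $\E\|(u(\tau)-k-4\eps)_+\|_1\leq2m^{1+4\theta'}$.

Put $m'=m^{1+\theta'}$. By Markov's inequality and~\eqref{ito}, with probability at least $1-m^{\theta'}$ the function $u(\tau)$ satisfies the hypotheses with $m'$ and $k+4\eps$ in place of $m$ and $k$. We iterate. The durations, the increments of level and the probabilities of failure are all summable, with sums at most $m^{\alpha/2}$. We conclude by continuity in time, with $\theta=\alpha/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:DG}]
Let $r=m^{\theta/(2d)}$, and cover $\T^d$ by $Cr^{-d}$ balls $B(x_i,r)$. Apply Lemma~\ref{lem:DG} with $k=\bar u(x_i)+2r$, to the datum equal to $u_0$ on $B(x_i,2r)$ and to $-R$ elsewhere. Except with probability $Ct_m^{1/2}$, we have $\|W\|_{C^3}\leq1$ on $[0,t_m]$. The solutions are then bounded, and by finite speed of propagation the modification is not felt on $B(x_i,r)$. A union bound gives $u(t_m)\leq\bar u+4r$, except with probability $Cm^{\theta/2}$. The lower bound is symmetric.
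\end{proof}

\subsection{Proof of Proposition~\ref{prop:return}}

It suffices to treat bounded data. The general case follows by mollification, $L^1$ contraction and lower semicontinuity.

\emph{Step 1: large amplitudes.} After a linear change of coordinates, the components of $a$ have distinct degrees $n_j\geq1$. Let $\|u_0\|_\infty\leq M$ with $M$ large. Set $U=u/M$, $t=M^{-1/2}t'$ and $x_j=M^{n_j-1/2}x_j'$. The new velocities $a_j(M\xi)/M^{n_j}$ converge to monomials, so~\eqref{nondeg} holds uniformly. The new nonzero frequencies have modulus at least $cM^{1/2}$, and the new $G^2$ is at most $CM^{-2}$.

Apply Lemma~\ref{lem:av} with $\psi=1$ on $[-2,2]$, and with $N\simeq M^{1/2}$ such that $\Pi_Ng$ is the mean of $g$. Up to a constant, $g$ differs from $U$ by at most $C(|U|-2)_+$. By~\eqref{ito} and comparison, this has expected $L^1$ norm at most $C/M$. As $U$ has zero mean, we get $\E\int_{1/2}^1\|U\|_1\dd t'\leq M^{-c}$. Comparing with the solution restarted from $0$, we obtain $\E\|U(1)\|_1\leq CM^{-c}$.

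By Lemma~\ref{lem:DG}, it follows that $\|u\|_\infty\leq M/2$ at a deterministic time at most $2M^{-1/2}$, except with probability $M^{-c}$. We iterate from $M=2^jR$ down to a large $R$. At a deterministic time $t_*\leq1$, we then have
\begin{equation}\label{down}
\P\big(\|u(t_*)\|_\infty>R\big)\leq CR^{-c}.
\end{equation}
The same argument with $W=0$, dilating time and space by a common factor, shows that unforced solutions with zero mean tend to $0$ in $L^1$, uniformly over bounded sets of $L^\infty$.

\emph{Step 2: moments.} By~\eqref{down}, \eqref{ito} and the Cauchy--Schwarz inequality,
\[
\E\|u(1)\|_\p^\p\leq CR^\p+CR^{-c/2}(1+\|u_0\|_\p^\p),
\]
and we take $R$ large. Next, let $\phi(q)=\sqrt{1+|q|^2}$, and apply It\^o's formula to $\int\phi(\nabla u)$ for the parabolic approximation. Since $\phi-q\cdot\nabla\phi=1/\phi$, the flux contributes $\int a'(u)\cdot\nabla u/\phi(\nabla u)\leq\|a'(u)\|_1$. The viscous term is nonpositive. The It\^o correction and the rate of quadratic variation of the martingale are bounded. Together with~\eqref{ito} and Fatou's lemma, this gives~\eqref{growth}.

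\emph{Step 3: small amplitudes.} By~\eqref{down} and~\eqref{growth}, with probability at least $1/2$ both solutions satisfy $\|u(t_*)\|_\infty\leq R$ and $|Du(t_*)|(\T^d)\leq C\V(u_0)$. Fix $m>0$. We claim that if $T$ is large, and if the noise is small enough in $C^3$ on $[t_*,T]$, then $\|u(T)\|_\infty\leq R+1$ and $\|u(T)\|_1\leq m$, whatever the state $u(t_*)$ bounded by $R$.

The first bound follows from the barriers. For the second, consider any sequence of solutions with noises tending to $0$. We use the following compactness theorem~\cite{Pan}. Under~\eqref{nondeg}, a bounded sequence is precompact in $L^1_{\rm loc}$ if, for each constant $k$, the distributions $\partial_t|z-k|+\dv(\operatorname{sign}(z-k)(A(z)-A(k)))$ are precompact in $W^{-1,q}_{\rm loc}$ for some $q>1$. Here they are sums of locally bounded measures and of divergences of functions tending uniformly to $0$, so the theorem applies. Every limit is an unforced entropy solution, and the uniform decay of Step 1 proves the claim.

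Finally, for small $m$, Proposition~\ref{prop:DG} with $\bar u=0$ gives $\|u(T+t_m)\|_\infty\leq\sigma$ with probability close to $1$. By~\eqref{LP}, $\frac\dd{\dd t}\int|Dz|\leq C\|W\|_{C^2}(1+\int|Dz|)$ for bounded solutions. So during the last two stages the total variation is at most multiplied by a constant and increased by a constant, both independent of $\sigma$.\qed

\section{Proof of Lemma~\ref{lem:LW}}\label{app:LW}

Let $h=C_d\ell^{1-1/d}m^{1/d}$ and $H_j=\{\pi_{j\#}f>h\}$, so that $|H_j|\leq m/h$. Suppose that the conclusion fails for every $j$. Then $f_0=f\prod_j\mathbf 1_{H_j}\circ\pi_j$ has mass greater than $m/2$. Define successively
\[
f_j=f_{j-1}\,\mathbf 1_{\{\pi_{j\#}f_{j-1}\geq h/(4d)\}}\circ\pi_j,\qquad j=1,\dots,d .
\]
Each step removes a mass at most $|H_j|h/(4d)\leq m/(4d)$, so $f_d\neq0$.

Let $\phi_j^t(x)=\Theta_j^{-1}(\Theta_j(x)+te_j)$. For small $\vartheta_d$, the Jacobians of the $\Theta_j$ lie in $[1/2,2]$. Hence, for almost every $x$ with $f_j(x)>0$,
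\[
\int f_{j-1}(\phi_j^t(x))\dd t\geq\frac h{8d}\geq\frac h{8d\ell}f_j(x).
\]
By induction, for almost every $x$ with $f_d(x)>0$,
\[
\int_{\R^d}f_0\big(\phi_1^{t_1}\circ\dots\circ\phi_d^{t_d}(x)\big)\dd t\geq\Big(\frac h{8d}\Big)^d\ell^{1-d}.
\]
The map $t\mapsto\phi_1^{t_1}\circ\dots\circ\phi_d^{t_d}(x)-t$ is $C\vartheta_d$-Lipschitz, so the left-hand side is at most $2m$. This is a contradiction for $C_d=16d$.\qed

\end{document}
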